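\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}{\mathrm{gen}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Seshadri constants of K\"ahler classes]{Seshadri constants of K\"ahler classes and\\ the Ein--K\"uchle--Lazarsfeld bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

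\begin{abstract}
The theorem of Ein, K\"uchle and Lazarsfeld bounds the Seshadri constant of a nef line bundle at a very general point from below by the degrees of subvarieties. We prove this bound for every nef $(1,1)$-class on a compact K\"ahler manifold, and we show that in this generality its dependence on the dimension is optimal up to a factor $2e$. Moreover, we attach to each K\"ahler class $\alpha$ a canonical meromorphic fibration whose general fibre $F$, of dimension $d$, satisfies $\eps^d\leq\alpha^d\cdot F\leq(d\eps)^d$, where $\eps$ is the Seshadri constant at a very general point. Lower bounds for the Gromov width of K\"ahler manifolds and of their covers follow.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Seshadri constants, introduced by Demailly \cite{Dem92b}, are the basic measure of local positivity in complex geometry. If $\alpha\in H^{1,1}(X,\R)$ is a nef class on a compact K\"ahler manifold $X$ of dimension $n$, and if $\mu$ is the blowup of a point $x\in X$ with exceptional divisor $E$, then
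$$\eps(\alpha,x):=\max\{t\geq0\mid \mu^*\alpha-tE\text{ is nef}\,\}.$$
At special points these numbers can be arbitrarily small, already for ample line bundles on surfaces \cite[\S5.2]{Laz04}. Very general points behave much better. Ein and Lazarsfeld \cite{EL93} proved that an ample line bundle on a surface has Seshadri constant at least $1$ at such a point. In arbitrary dimension, Ein, K\"uchle and Lazarsfeld \cite{EKL95} proved the following: if $L$ is a nef line bundle on a projective variety, and if $L^k\cdot V\geq(kr)^k$ for all $k\geq 1$ and all $k$-dimensional subvarieties $V$ through a very general point, then $\eps(L,x)\geq r$ at a very general point $x$. For nef and big line bundles this gives the bound $1/n$, which was slightly improved in \cite{Nak05,Bal22}. Hwang and Keum \cite{HK03} showed that a Seshadri constant which is small compared to the volume forces the variety to be fibred.

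All these results concern algebraic classes. The problem of extending the Ein--K\"uchle--Lazarsfeld bound to arbitrary $(1,1)$-classes goes back, as far as we know, to Tosatti's account of transcendental Seshadri constants in \cite[\S4.4]{Tos18}. The algebraic proof counts sections in order to produce a family of divisors with a moving singular point, differentiates their equations with respect to the parameter, and intersects the result with curves. None of these steps is available for a transcendental class: there are no sections, and $X$ need not contain any curve.

In this paper we solve this problem. There are two main results:
\begin{enumerate}[\normalfont (a)]
\item the Ein--K\"uchle--Lazarsfeld bound holds, with the same constant, for all nef classes on compact K\"ahler manifolds, and
\item the Seshadri constant of a K\"ahler class at a very general point is determined, up to a factor at most $n$, by the volume of the fibres of one canonical meromorphic fibration.
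\end{enumerate}

\smallskip

\paragraph{\textbf{Notation.}}
Manifolds are connected, and a \emph{subvariety} is an irreducible closed analytic subset. We write $\alpha^k\cdot V=\int_V\alpha^k$ when $\dim V=k$. A subset of an irreducible compact complex space is \emph{thin} if it lies in a countable union of proper subvarieties. A property holds at a \emph{very general} point if it holds outside a thin set. By Baire's theorem, the complement of a thin set is dense.

\medskip

\noindent{\sc The first main result}

\begin{thmA}\label{thm:A}
Let $X$ be a compact K\"ahler manifold, let $\alpha\in H^{1,1}(X,\R)$ be a nef class, and let $r>0$. Assume that there is a thin set $B\subseteq X$ such that
$$\alpha^k\cdot V\geq(kr)^k$$
for all $k\geq1$ and all $k$-dimensional subvarieties $V\not\subseteq B$. Then $\eps(\alpha,x)\geq r$ at a very general point $x\in X$.
\end{thmA}

To our knowledge this is new also when $X$ is projective and $\alpha$ lies outside the real N\'eron--Severi space. In particular, if $\alpha^{\dim V}\cdot V\geq1$ for every $V$, then $\eps(\alpha,x)\geq1/n$ at a very general point. For line bundles it is conjectured that $1/n$ can be replaced by $1$, see \cite[Conjecture 5.2.4]{Laz04}. We make no progress on that conjecture. For real classes, however, the order $1/n$ is the right one.

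\begin{prop}\label{pro:sharp}
For each $n\geq2$ there is a K\"ahler class $\alpha$ on a projective manifold $X$ of dimension $n$ such that $\alpha^{\dim V}\cdot V\geq1$ for every subvariety $V$, and
$$\eps(\alpha,x)\leq\frac{2n}{(n+1)\sqrt[n]{n!}}<\frac{2e}{n+1}\quad\text{for all }x\in X.$$
\end{prop}

Since Theorem \ref{thm:A} needs no integrality, it applies to every K\"ahler form viewed as a symplectic form. The \emph{Gromov width} of a symplectic manifold is the supremum of $\pi\rho^2$ over the radii $\rho$ of standard balls of the same dimension which embed into it symplectically. The fundamental group of $X$ is \emph{generically large} if the positive dimensional compact subvarieties of the universal cover all project into one thin subset of $X$.

\begin{cor}\label{cor:width}
Let $(X,\omega)$ be a compact K\"ahler manifold.
\begin{enumerate}[\normalfont (a)]
\item If $\alpha=\{\omega\}$ satisfies the assumption of Theorem \ref{thm:A}, then the Gromov width of $(X,\omega)$ is at least $r$.
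\item If $\pi_1(X)$ is residually finite and generically large, then $X$ has finite \'etale covers of arbitrarily large Gromov width. In particular, the universal cover of $X$ has infinite Gromov width.
\end{enumerate}
\end{cor}

For ample line bundles, the growth of Seshadri constants on covers was studied in \cite{DD19}.

\medskip

\noindent{\sc The second main result}

\medskip

We deduce Theorem \ref{thm:A} from a more precise statement. Let $\alpha$ be a K\"ahler class. Then $\eps(\alpha,x)$ takes its maximal value $\eps_\gen(\alpha)$ at a very general point. A subvariety $V\ni x$ of dimension $k\geq1$ is a \emph{Seshadri subvariety at $x$} if
$$\alpha^k\cdot V=\eps(\alpha,x)^k\mult_xV.$$
Such subvarieties exist at every point. Their multiplicities are not controlled, so by themselves they do not relate $\eps_\gen(\alpha)$ to volumes. The next theorem says that they generate a fibration whose fibres do. By a fibre of a meromorphic map from $X$ we mean the image in $X$ of a fibre of its graph.

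\begin{thmA}\label{thm:B}
Let $\alpha$ be a K\"ahler class on a compact K\"ahler manifold $X$ of positive dimension. Then there is a dominant meromorphic map $X\dashrightarrow T$ to an irreducible compact complex space, possibly a point, whose general fibre $F$ is irreducible of dimension $d\geq1$, such that:
\begin{enumerate}[\normalfont (a)]
\item we have
$$\frac1d\big(\alpha^d\cdot F\big)^{1/d}\leq\eps_\gen(\alpha)\leq\big(\alpha^d\cdot F\big)^{1/d},$$
\item for a very general $x\in X$, the fibre through $x$ is the smallest subvariety $G\ni x$ which contains all Seshadri subvarieties at very general points of $G$.
\end{enumerate}
\end{thmA}

For instance, if $X$ has no dominant meromorphic map to a space of dimension strictly between $0$ and $n$, then $\eps_\gen(\alpha)\geq\frac1n(\alpha^n)^{1/n}$ for all K\"ahler classes $\alpha$ on $X$.

The outline of the proof, and in particular the gap argument in Section \ref{sec:gap}, comes from \cite{EKL95}. The three algebraic steps mentioned above are replaced as follows. The family of divisors becomes a single current on $X\times X$ with a large Lelong number along the diagonal. Currents concentrated on the diagonal go back to Demailly and P\u aun \cite{DP04}. We need the exact size of the Lelong number, and we obtain it from Witt Nystr\"om's formula for the derivative of the volume \cite{WN24}. Differentiation becomes Kiselman's attenuation of singularities \cite{Kis78,Kis94}. On a compact manifold attenuation usually costs positivity, as in \cite{Dem92a}. We attenuate only in the parameter, and then nothing is lost. Finally, B\'ezout's inequality on curves becomes a statement about pseudoeffective classes on Seshadri subvarieties of any dimension.

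Multiplicities at a very general point also play a role in recent work on the Nonvanishing conjecture, surveyed in \cite{Jet26}. We use nothing from that work.

\smallskip

\paragraph{\textbf{On the organisation of the paper.}}
Part \ref{part:prelim} states the known results which we use and draws their first consequences. Part \ref{part:moving} contains the analytic core, which ends with Theorem \ref{thm:trap}. The results stated above are proved in Part \ref{part:proofs}.

\part{Preliminaries}\label{part:prelim}

\section{Preliminaries: currents and volumes}

\subsection{Lelong numbers}\label{subsec:lelong}
We normalise $dd^c=\frac i\pi\partial\overline\partial$, so that $\log|z|$ has Lelong number $1$ at the origin. If $\theta$ is a smooth closed real $(1,1)$-form, a quasi-psh function $\varphi$ is \emph{$\theta$-psh} if $\theta+dd^c\varphi\geq0$. In local coordinates its Lelong number at $x$ satisfies
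$$\nu(\varphi,x)=\lim_{r\to0}\frac{\sup_{|z-x|\leq r}\varphi}{\log r}\quad\text{and}\quad\varphi(z)\leq\nu(\varphi,x)\log|z-x|+O(1).$$
We give the constant function $-\infty$ the Lelong number $+\infty$. For a closed positive $(1,1)$-current $R$ and a subvariety $Z$ we put $\nu(R,Z):=\inf_{z\in Z}\nu(R,z)$.

A \emph{K\"ahler current} is a closed $(1,1)$-current which dominates a K\"ahler form, and a class is \emph{big} if it contains one. If $R$ is a K\"ahler current and $E$ is a prime divisor, then $R-\nu(R,E)[E]$ is a K\"ahler current by Siu's decomposition theorem.

Let $b\colon W\to M$ be the blowup of a compact K\"ahler manifold along a submanifold $Z$, and let $E=b^{-1}(Z)$. Then $b^*$ is a bijection from the closed positive currents in a class $\beta$ to those in $b^*\beta$. Its inverse $b_*$ preserves K\"ahler currents, and $\nu(b^*R,E)=\nu(R,Z)$.

We use Demailly's regularisation theorem \cite{Dem92a} and Kiselman's minimum principle \cite{Kis78} in the following forms.

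\begin{thm}\label{thm:Demailly}
Let $M$ be a compact K\"ahler manifold, let $R$ be a K\"ahler current in the class of a smooth form $\theta$, and let $\delta>0$. Then there exist a $\theta$-psh function $\Phi$, a nonzero coherent ideal sheaf $\mathfrak a$ and a constant $c>0$ such that $\nu(\Phi,z)\geq\nu(R,z)-\delta$ for all $z\in M$, and locally
$$\Phi=c\log\big(|f_1|+\dots+|f_\ell|\big)+O(1),$$
where $f_1,\dots,f_\ell$ are local generators of $\mathfrak a$.
\end{thm}

\begin{thm}\label{thm:Kiselman}
Let $\Omega\subseteq\C^m$ be a ball, and let $h(y,\rho)$ be a psh function on $\Omega\times\{\operatorname{Re}\rho<\rho_0\}$ which does not depend on $\operatorname{Im}\rho$. Then $y\mapsto\inf_{\rho<\rho_0}h(y,\rho)$ is psh or identically $-\infty$.
\end{thm}

\subsection{Volumes}
We denote by $\vol$ Boucksom's volume of $(1,1)$-classes. The following statements are proved in \cite{Bou02} and \cite{DP04}.

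\begin{thm}\label{thm:DP}
Let $M$ be a compact K\"ahler manifold of dimension $m$.
\begin{enumerate}[\normalfont (a)]
\item The function $\vol$ is continuous on $H^{1,1}(M,\R)$, and it is positive exactly on big classes. If $\gamma$ is nef, then $\vol(\gamma)=\gamma^m$.
\item A nef class $\gamma$ is K\"ahler if and only if $\gamma^{\dim V}\cdot V>0$ for every subvariety $V$ of positive dimension.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:WN}
Let $M$ be a compact K\"ahler manifold of dimension $m$, and let $E\subseteq M$ be a smooth connected hypersurface. Let $\gamma$ be a class which contains a K\"ahler current $R$ with $\nu(R,E)=0$. Then $s\mapsto\vol(\gamma-sE)$ is differentiable at $0$, and
$$\frac{d}{ds}\Big|_{s=0}\vol(\gamma-sE)=-m\vol_{M|E}(\gamma)\geq-m\vol(\gamma|_E).$$
\end{thm}

The assumption says that $E$ meets the K\"ahler locus of $\gamma$, see \cite[Theorem 3.17]{Bou04}, and the equality is \cite[Theorem C]{WN24}. The restricted volume $\vol_{M|E}(\gamma)$ is the supremum of the masses of the restrictions to $E$ of K\"ahler currents with analytic singularities in $\gamma$, computed away from their poles. This gives the inequality.

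\section{Preliminaries: Seshadri constants}

\subsection{Seshadri subvarieties}
Let $\alpha$ be a nef class on a compact K\"ahler manifold $X$, and let $\mu$ be the blowup of $x\in X$ with exceptional divisor $E$. If $V$ is a subvariety of dimension $k\geq1$ with strict transform $\widetilde V$, then
\begin{equation}\label{eq:strict}
(\mu^*\alpha-sE)^k\cdot\widetilde V=\alpha^k\cdot V-s^k\mult_xV.
\end{equation}
By additivity, every effective $k$-cycle $V$ therefore satisfies
\begin{equation}\label{eq:seshadri}
\alpha^k\cdot V\geq\eps(\alpha,x)^k\mult_xV.
\end{equation}

\begin{lem}\label{lem:exists}
If $\alpha$ is K\"ahler, then there is a Seshadri subvariety at every point $x\in X$.
\end{lem}

\begin{proof}
We have $\eps(\alpha,x)>0$. The class $\mu^*\alpha-\eps(\alpha,x)E$ is nef and not K\"ahler, and its restriction to $E$ is K\"ahler. By Theorem \ref{thm:DP}(b) it has degree zero on the strict transform of some positive dimensional subvariety $V$. Then \eqref{eq:strict} gives equality in \eqref{eq:seshadri}, and $x\in V$ because $\alpha^k\cdot V>0$.
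\end{proof}

The next lemma is our substitute for B\'ezout's inequality.

\begin{lem}\label{lem:Bezout}
Let $\theta$ be a smooth form in a nef class $\alpha$ on a compact K\"ahler manifold $X$. Let $x\in X$ and $0<\lambda\leq\eps(\alpha,x)$, and let $V\ni x$ be a subvariety of dimension $k\geq1$ with $\alpha^k\cdot V=\lambda^k\mult_xV$. Then every $\theta$-psh function $\psi$ with $\nu(\psi,x)>\lambda$ is identically $-\infty$ on $V$.
\end{lem}

\begin{proof}
Let $\widehat V\to\widetilde V$ be a resolution with $\widehat V$ K\"ahler, and let $\beta_s$ be the pullback of $\mu^*\alpha-sE$ to $\widehat V$. The classes $\beta_0$ and $\beta_\lambda$ are nef, and \eqref{eq:strict} gives $\beta_0^k>0$ and $\beta_\lambda^k=0$. By Theorem \ref{thm:DP}(a), the class $\beta_0$ is big and $\beta_\lambda$ is not.

Set $t:=\nu(\psi,x)$. The current $\mu^*(\theta+dd^c\psi)-t[E]$ is positive. If $\psi$ is finite at some point of $V$, then this current can be pulled back to $\widehat V$, so $\beta_t$ is pseudoeffective. But then
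$$\beta_\lambda=\Big(1-\frac\lambda t\Big)\beta_0+\frac\lambda t\beta_t$$
is big, a contradiction.
\end{proof}

\subsection{Cycle spaces and flatness}\label{subsec:cycles}
Let $\mathcal C_k(X)$ be the Barlet space of nonzero effective $k$-cycles on a compact K\"ahler manifold $X$, and let $|V|$ denote the support of a cycle $V$. We use the following facts from \cite{Fuj78} and \cite[Chapter 4]{BM19}. For a K\"ahler class $\alpha$, the function $V\mapsto\alpha^k\cdot V$ is locally constant on $\mathcal C_k(X)$ and has compact sublevel sets. In particular, $\mathcal C_k(X)$ has countably many irreducible components, all of them compact. The reduced irreducible cycles form a Zariski open subset. For each $m\geq1$, the pairs $(V,x)$ with $\mult_xV\geq m$ form a closed analytic subset of $\mathcal C_k(X)\times X$.

We also use standard properties of flat holomorphic maps \cite[Chapter 3]{Fis76}. The flat locus is open, flatness is preserved by base change, and flat maps are open. A proper holomorphic map to a manifold is flat over a dense Zariski open subset of the target.

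\begin{lem}\label{lem:generic}
Let $\alpha$ be a K\"ahler class on a compact K\"ahler manifold $X$, and let $S(x)$ be the union of all Seshadri subvarieties at $x$. Then there exist a countable union $B_0$ of proper subvarieties of $X$, and countably many subvarieties $\Sigma_i\subseteq X\times X$, such that for each $x\in X\setminus B_0$:
\begin{enumerate}[\normalfont (a)]
\item $\eps(\alpha,x)=\eps_\gen(\alpha):=\max_{x'\in X}\eps(\alpha,x')$,
\item $S(x)=\{x'\in X\mid (x,x')\in\Sigma_i\text{ for some }i\}$,
\item the first projection $\Sigma_i\to X$ is flat at all points over $x$, for every $i$.
\end{enumerate}
\end{lem}

\begin{proof}
For $k,m\geq1$ and for an irreducible component $\mathcal C$ of $\mathcal C_k(X)$, consider the set of pairs $(V,x)\in\mathcal C\times X$ with $\mult_xV\geq m$. Let $P_j$ run through the irreducible components of all these sets, each taken together with its $k$ and $m$. Let $e_j\colon P_j\to X$ be the projection, and set $\lambda_j:=(\alpha^k\cdot V/m)^{1/k}$ for $(V,x)\in P_j$. By \eqref{eq:seshadri} and Lemma \ref{lem:exists},
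$$\eps(\alpha,x)=\min\{\lambda_j\mid x\in e_j(P_j)\}.$$
Let $B_0$ be the union of those subvarieties $e_j(P_j)$ which differ from $X$. For $x\notin B_0$ the minimum is taken exactly over the indices with $e_j$ surjective, and these indices occur for every point of $X$. This proves (a).

Put $\lambda:=\eps_\gen(\alpha)$. Assume that $\lambda_j=\lambda$, that $(V,x)\in P_j$ and that $x\notin B_0$. Then equality holds in \eqref{eq:seshadri} for $V$, hence for each of its components. Thus all components of $V$ are Seshadri subvarieties at $x$. Conversely, each Seshadri subvariety at $x$ is such a cycle $V$. By Remmert's theorem the sets
$$\{(x,x')\mid x'\in|V|\text{ for some }(V,x)\in P_j\},\quad\text{where }\lambda_j=\lambda,$$
are closed analytic, and their irreducible components $\Sigma_i$ satisfy (b). We obtain (c) by enlarging $B_0$.
\end{proof}

\part{Currents with a moving pole}\label{part:moving}

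In this part $Y$ is a compact K\"ahler manifold of dimension $d\geq1$. We denote by $p_1$ and $p_2$ the projections of $Y\times Y$, and by $\Delta$ its diagonal. In a point $(y,u)\in Y\times Y$ we think of $u$ as the parameter.

\section{Concentration along the diagonal}

\begin{prop}\label{pro:diagonal}
Let $\alpha$ be a nef class on $Y$, and let $t>0$ satisfy $t^d<\alpha^d$. Then there is a K\"ahler class $\eta$ on $Y$ such that $p_1^*\alpha+p_2^*\eta$ contains a K\"ahler current $R$ with $\nu(R,\Delta)\geq t$.
\end{prop}

\begin{proof}
Fix a K\"ahler form $\omega$ on $Y$; we denote its class by the same letter.

\medskip

\emph{Step 1.}
We first reduce to the case where $\alpha$ is K\"ahler. By Theorem \ref{thm:DP}(a) there is a current $R_0\in\alpha$ with $R_0\geq\kappa\omega$ for some $\kappa>0$. For small $\delta>0$, the K\"ahler class $\alpha':=(1-\delta)\alpha+\delta\kappa\omega$ satisfies $(\alpha')^d>t^d$. If $R'$ is a current as in the statement for $\alpha'$, then $R'+\delta p_1^*(R_0-\kappa\omega)$ is one for $\alpha$.

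\medskip

\emph{Step 2.}
Let $b\colon W\to Y\times Y$ be the blowup of $\Delta$, let $E:=b^{-1}(\Delta)$, and set $q_i:=p_i\circ b$. For $N>0$ consider the classes
$$\gamma_s:=q_1^*\alpha+Nq_2^*\omega-sE.$$
We claim that for $N$ large we have
\begin{equation}\label{eq:choiceN}
\gamma_t^{2d}>0,\qquad\text{and}\qquad\gamma_s|_E\text{ is nef for all }0\leq s\leq t.
\end{equation}

The fibre of $q_2$ over $u$ is the blowup of $Y$ at $u$, and $q_1^*\alpha-tE$ has top self-intersection $\alpha^d-t^d$ on it. Hence $\gamma_t^{2d}$ is a polynomial of degree $d$ in $N$ with the positive leading coefficient
$$\binom{2d}{d}\,(\alpha^d-t^d)\int_Y\omega^d.$$
Further, $q_1$ and $q_2$ restrict to the same projective bundle $E\to Y$, and $-E|_E$ is relatively ample. Thus $\gamma_t|_E$ is K\"ahler for $N$ large. As $\gamma_0|_E$ is nef, the claim follows by convexity. We fix such an $N$.

\medskip

\emph{Step 3.}
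The class $\gamma_s$ is K\"ahler for all small $s>0$. Set
$$\tau:=\sup\{s>0\mid\gamma_s\text{ is big}\}.$$
We check that Theorem \ref{thm:WN} applies to $\gamma_s$ and $E$ whenever $0<s<\tau$. Pick $s'\in(s,\tau)$ and a K\"ahler current $R'\in\gamma_{s'}$. Then $R'':=R'-\nu(R',E)[E]$ is a K\"ahler current in $\gamma_{s''}$ for some $s''\geq s'$, and $\nu(R'',E)=0$. Pick also $s_0\in(0,s)$ such that $\gamma_{s_0}$ is K\"ahler. A suitable convex combination of $R''$ and of a K\"ahler form in $\gamma_{s_0}$ is a K\"ahler current in $\gamma_s$ with Lelong number zero along $E$.

\medskip

\emph{Step 4.}
We now show that $\tau>t$. Assume that $\tau\leq t$. By Step 3, Theorem \ref{thm:WN} and \eqref{eq:choiceN}, for $0<s<\tau$ we have
$$\frac{d}{ds}\vol(\gamma_s)\geq-2d\,\gamma_s^{2d-1}\cdot E=\frac{d}{ds}\gamma_s^{2d}.$$
Since $\vol(\gamma_0)=\gamma_0^{2d}$ and the volume is continuous, we get $\vol(\gamma_\tau)\geq\gamma_\tau^{2d}$. By \eqref{eq:choiceN} the function $s\mapsto\gamma_s^{2d}$ is non-increasing on $[0,t]$, so
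$$\vol(\gamma_\tau)\geq\gamma_t^{2d}>0.$$
Hence $\gamma_\tau$ is big. As the big cone is open, this contradicts the definition of $\tau$.

Therefore $\gamma_t$ contains a K\"ahler current $R_1$. By \S\ref{subsec:lelong}, the current $R:=b_*(R_1+t[E])$ and the class $\eta:=N\omega$ have the required properties.
\end{proof}

\section{Differentiation in the parameter}

The following lemma plays the role of differentiating a family of sections $a$ times with respect to the parameter. It is essential that the form $\theta$ does not change.

\begin{lem}\label{lem:differentiate}
Let $\theta$ be a smooth closed real $(1,1)$-form on $Y$, let $U\subseteq\C^d$ be a ball centred at $0$, and let $\Phi$ be a $p_1^*\theta$-psh function on $Y\times U$. For each $a>0$ there is a function $\psi$ on $Y$, which is $\theta$-psh or identically $-\infty$, such that for all $y\in Y$:
\begin{enumerate}[\normalfont (a)]
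\item if $\nu\big(\Phi(y,\cdot),0\big)<a$, then $\psi(y)>-\infty$,
\item $\nu(\psi,y)\geq\nu\big(\Phi,(y,0)\big)-a$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\rho_0\in\R$ such that $U$ contains the closed ball of radius $e^{\rho_0}$ centred at $0$. For $\rho\in\C$ with $\operatorname{Re}\rho<\rho_0$ set
$$h(y,\rho):=\sup_{|w|\leq1}\Phi(y,e^\rho w).$$
This is a supremum of $p_1^*\theta$-psh functions, and it is upper semicontinuous because $w$ ranges over a compact set. Hence $h$ is $p_1^*\theta$-psh. It does not depend on $\operatorname{Im}\rho$. Adding a local potential of $\theta$ and applying Theorem \ref{thm:Kiselman}, we see that
$$\psi(y):=\inf_{\rho<\rho_0}\big(h(y,\rho)-a\rho\big)$$
is $\theta$-psh or identically $-\infty$.

Under the assumption of (a), the function $h(y,\cdot)$ is finite and non-decreasing on $(-\infty,\rho_0)$, and $h(y,\rho)/\rho$ converges to a number smaller than $a$ as $\rho\to-\infty$. Thus $h(y,\rho)-a\rho\to+\infty$ as $\rho\to-\infty$, and the infimum is finite.

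For (b), set $\nu:=\nu\big(\Phi,(y,0)\big)$. In local coordinates near $(y,0)$ we have $\Phi(y',w)\leq\nu\log(|y'-y|+|w|)+O(1)$. The choice $\rho=\log|y'-y|$ gives
$$\psi(y')\leq(\nu-a)\log|y'-y|+O(1)$$
for $y'\neq y$ close to $y$, which proves (b).
\end{proof}

The lemma involves two kinds of Lelong numbers, and we have to compare them. Let $\mathfrak a$ be a coherent ideal sheaf on $Y\times Y$, and let $z=(y,u)$. We denote by $\ord_z\mathfrak a$ the order of $\mathfrak a$ at $z$, and by $\ord'_z\mathfrak a$ the order at $z$ of its restriction to $\{y\}\times Y$, which may be infinite. Clearly $\ord'_z\mathfrak a\geq\ord_z\mathfrak a$. For each integer $m$ the set $\{z\mid\ord'_z\mathfrak a\geq m\}$ is closed analytic: locally it is cut out by the $u$-derivatives of order less than $m$ of generators of $\mathfrak a$. The next lemma is a variant of an observation in \cite[\S2]{EKL95}.

\begin{lem}\label{lem:orders}
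Let $Z\subseteq Y\times Y$ be a subvariety with $p_1(Z)=Y$. If $\ord'_z\mathfrak a\geq m$ for all $z\in Z$, then $\ord_z\mathfrak a\geq m$ for all $z\in Z$.
\end{lem}

\begin{proof}
The conclusion is a closed condition on $z$. We may thus assume that $Z$ is smooth at $z$ and that $p_1|_Z$ is a submersion there. Then $Z$ contains a local holomorphic section $y\mapsto(y,\sigma(y))$ through $z$. In local coordinates, expand a germ $f\in\mathfrak a_z$ as
$$f(y,u)=\sum\nolimits_I f_I(y)\big(u-\sigma(y)\big)^I.$$
The assumption at the points $(y,\sigma(y))$ says that $f_I\equiv0$ for $|I|<m$. Hence $f$ has order at least $m$ at $z$.
\end{proof}

\section{The gap argument}\label{sec:gap}

We now show that if the volume is large, then Seshadri subvarieties are trapped in proper subvarieties.

\begin{thm}\label{thm:trap}
Let $\alpha$ be a nef class on $Y$, let $\lambda>0$ satisfy $\alpha^d>(d\lambda)^d$, and let $B\subseteq Y$ be a thin set. Then there exist a subvariety $G\subsetneq Y$ with $G\not\subseteq B$, and a nonempty Zariski open subset $G^\circ\subseteq G$, with the following property. If $y\in G^\circ$ satisfies $\eps(\alpha,y)\geq\lambda$, and if $V\ni y$ is a subvariety of dimension $k\geq1$ with $\alpha^k\cdot V=\lambda^k\mult_yV$, then $V\subseteq G$.
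\end{thm}

\begin{proof}
\emph{Step 1.}
Fix a smooth form $\theta\in\alpha$, and fix $t$ with $d\lambda<t<(\alpha^d)^{1/d}$. Apply Proposition \ref{pro:diagonal} with a number slightly larger than $t$, and then Theorem \ref{thm:Demailly}. We obtain a K\"ahler form $\eta$ on $Y$ and a $(p_1^*\theta+p_2^*\eta)$-psh function $\Phi$ whose Lelong numbers on $\Delta$ are at least $t$. Moreover, there are a nonzero coherent ideal sheaf $\mathfrak a$ and a constant $c>0$ such that for every $z=(y,u)$ we have
\begin{equation}\label{eq:orders}
\nu(\Phi,z)=c\ord_z\mathfrak a\quad\text{and}\quad\nu\big(\Phi(y,\cdot),u\big)=c\ord'_z\mathfrak a.
\end{equation}
For $a>0$ set
$$D(a):=\{z\in Y\times Y\mid c\ord'_z\mathfrak a\geq a\}.$$
These sets are closed analytic, and they decrease as $a$ grows. They lie in the zero set of $\mathfrak a$, so they differ from $Y\times Y$. We have $\Delta\subseteq D(t)$.

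\medskip

\emph{Step 2.}
Since $t>d\lambda$, there are numbers $0<a_0<a_1<\dots<a_d\leq t$ with $a_{j+1}-a_j>\lambda$ for all $j$. Starting from $j=d$, choose irreducible components $Z_j$ of $D(a_j)$ such that
$$\Delta\subseteq Z_d\subseteq Z_{d-1}\subseteq\dots\subseteq Z_0.$$
These $d+1$ subvarieties have dimensions between $d$ and $2d-1$. Hence $Z_j=Z_{j+1}$ for some $j$. Put $Z:=Z_j$ and $a:=a_j$. As $Z\supseteq\Delta$, both projections map $Z$ onto $Y$. Lemma \ref{lem:orders} and \eqref{eq:orders} therefore give
\begin{equation}\label{eq:gap}
\nu(\Phi,z)\geq a_{j+1}>a+\lambda\quad\text{for all }z\in Z.
\end{equation}
Let $Z^\circ$ be the set of points of $Z$ which lie on no other irreducible component of $D(a)$.

\medskip

\emph{Step 3.}
Let $(y,u)\in Z^\circ$ be a point with $\eps(\alpha,y)\geq\lambda$, and let $V\ni y$ be a subvariety of dimension $k\geq1$ with $\alpha^k\cdot V=\lambda^k\mult_yV$. We claim that
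\begin{equation}\label{eq:trapped}
V\times\{u\}\subseteq Z.
\end{equation}

Choose a coordinate ball $U$ centred at $u$ and a smooth potential $\chi$ of $\eta$ on $U$. Then $\Phi+p_2^*\chi$ is $p_1^*\theta$-psh on $Y\times U$. Let $\psi$ be the function which Lemma \ref{lem:differentiate} associates to it and to $a$. By \eqref{eq:gap} and Lemma \ref{lem:differentiate}(b) we have $\nu(\psi,y)>\lambda$. Hence $\psi$ is identically $-\infty$ on $V$: this is trivial if $\psi\equiv-\infty$, and otherwise it follows from Lemma \ref{lem:Bezout}. Now Lemma \ref{lem:differentiate}(a) and \eqref{eq:orders} show that $V\times\{u\}\subseteq D(a)$. This set is irreducible and meets $Z^\circ$, which proves \eqref{eq:trapped}.

\medskip

\emph{Step 4.}
For $u\in Y$ set $Z_u:=\{y\in Y\mid(y,u)\in Z\}$. The points $u$ with $Z_u=Y$ form a proper closed analytic subset of $Y$. Since both projections map $Z$ onto $Y$, a very general point $(y_0,u)\in Z$ lies in $Z^\circ$ and satisfies $y_0\notin B$ and $Z_u\neq Y$. Fix such a point, and let $G$ be an irreducible component of $Z_u$ through $y_0$. Let $G^\circ$ consist of the points $y\in G$ with $(y,u)\in Z^\circ$ which lie on no other component of $Z_u$. It is a nonempty Zariski open subset of $G$. For $y$ and $V$ as in the statement, \eqref{eq:trapped} gives $V\subseteq Z_u$, and hence $V\subseteq G$.
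\end{proof}

\part{The Seshadri fibration}\label{part:proofs}

\section{Saturated subvarieties}\label{sec:saturated}

In this section $\alpha$ is a K\"ahler class on a compact K\"ahler manifold $X$ of positive dimension. We set $\lambda:=\eps_\gen(\alpha)$, and we fix $B_0$, $S(x)$ and $\Sigma_i$ as in Lemma \ref{lem:generic}.

\begin{dfn}
A subvariety $F\subseteq X$ is \emph{saturated} if $F\not\subseteq B_0$, and $S(x)\subseteq F$ for all $x\in F\setminus B_0$.
\end{dfn}

The manifold $X$ itself is saturated. Every saturated subvariety has positive dimension by Lemma \ref{lem:exists}.

\begin{lem}\label{lem:saturated}
Let $G\subseteq X$ be a subvariety with $G\not\subseteq B_0$.
\begin{enumerate}[\normalfont (a)]
\item If the points $x\in G\setminus B_0$ with $S(x)\subseteq G$ are dense in $G$, then $G$ is saturated.
\item If $G$ is an irreducible component of the intersection of two saturated subvarieties, then $G$ is saturated.
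\end{enumerate}
\end{lem}

\begin{proof}
For (a), let $x\in G\setminus B_0$ and $x'\in S(x)$, so that $(x,x')\in\Sigma_i$ for some $i$. Choose points $x_\ell\in G\setminus B_0$ with $S(x_\ell)\subseteq G$ and $x_\ell\to x$. The projection $\Sigma_i\to X$ is flat, hence open, near $(x,x')$. Thus there are points $(x_\ell,x'_\ell)\in\Sigma_i$ which converge to $(x,x')$. We have $x'_\ell\in S(x_\ell)\subseteq G$, so $x'\in G$.

For (b), let $x\in G\setminus B_0$ lie on no other component of the intersection. Each Seshadri subvariety at $x$ is irreducible and lies in the intersection, hence it lies in $G$. Now apply (a).
\end{proof}

Let $d$ be the smallest integer such that the union of all saturated subvarieties of dimension $d$ is not thin. Then $1\leq d\leq\dim X$. Choose a countable union $B_1\supseteq B_0$ of proper subvarieties of $X$ which contains all saturated subvarieties of dimension less than $d$. Let $\mathcal F$ be the set of saturated subvarieties of dimension $d$ which are not contained in $B_1$. The union of the members of $\mathcal F$ is not thin.

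\begin{prop}\label{pro:minimal}
Let $F\in\mathcal F$.
\begin{enumerate}[\normalfont (a)]
\item Every saturated subvariety which meets $F\setminus B_1$ contains $F$. In particular, two distinct members of $\mathcal F$ meet only inside $B_1$.
\item We have $\lambda^d\leq\alpha^d\cdot F\leq(d\lambda)^d$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F'$ be saturated, and let $x\in(F\cap F')\setminus B_1$. A component of $F\cap F'$ through $x$ is saturated by Lemma \ref{lem:saturated}(b), and it is not contained in $B_1$. So it has dimension at least $d$, and it equals $F$. This proves (a).

The first inequality in (b) is \eqref{eq:seshadri} at a point of $F\setminus B_0$. Assume that the second one fails. Let $g\colon Y\to F$ be a resolution which is an isomorphism over the smooth locus of $F$, with $Y$ K\"ahler. The class $g^*\alpha$ is nef and $(g^*\alpha)^d>(d\lambda)^d$. Apply Theorem \ref{thm:trap} to it and to the thin set
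$$B:=g^{-1}\big((B_1\cap F)\cup\Sing F\big),$$
and let $G^\circ\subseteq G\subsetneq Y$ be the resulting sets. As $B$ is a countable union of subvarieties and $G\not\subseteq B$, the set $G^\circ\setminus B$ is dense in $G$.

Let $y\in G^\circ\setminus B$ and $x:=g(y)$. The map $Y\to X$ is an embedding near $y$, and $y$ is the only preimage of $x$. So it lifts to a holomorphic map from the blowup of $Y$ at $y$ to the blowup of $X$ at $x$, under which the exceptional divisor pulls back to the exceptional divisor. Therefore
$$\eps(g^*\alpha,y)\geq\eps(\alpha,x)=\lambda.$$
Let $V$ be a Seshadri subvariety at $x$, of dimension $k$. Since $F$ is saturated, $V\subseteq F$. The strict transform $V'\subseteq Y$ of $V$ satisfies
$$(g^*\alpha)^k\cdot V'=\alpha^k\cdot V=\lambda^k\mult_xV=\lambda^k\mult_yV'.$$
By the choice of $G$ we get $V'\subseteq G$. Thus $S(x)\subseteq g(G)$.

It follows from Lemma \ref{lem:saturated}(a) that $g(G)$ is saturated. But $g(G)$ has dimension less than $d$ and is not contained in $B_1$, which contradicts the choice of $B_1$.
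\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We keep the notation of Section \ref{sec:saturated}. It remains to assemble members of $\mathcal F$ into a fibration.

\medskip

\emph{Step 1.}
By Proposition \ref{pro:minimal}(b) and \S\ref{subsec:cycles}, the Zariski closure of $\mathcal F$ in $\mathcal C_d(X)$ is compact. The union of the members of $\mathcal F$ is not thin, so this closure has an irreducible component $T$ whose cycles cover $X$. The set $\mathcal F\cap T$ is Zariski dense in $T$. Hence the reduced irreducible cycles form a dense Zariski open subset $T^\circ\subseteq T$, and the incidence space
$$\mathcal U:=\{(x,F)\in X\times T\mid x\in|F|\}$$
is irreducible of dimension $\dim T+d$.

\medskip

\emph{Step 2.}
We claim that
\begin{equation}\label{eq:allmembers}
S(x)\subseteq|F|\quad\text{for all }(x,F)\in\mathcal U\text{ with }x\notin B_0.
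\end{equation}
Fix $i$, and consider the compact analytic sets
$$Q:=\{(x,x',F)\mid(x,x')\in\Sigma_i,\ (x,F)\in\mathcal U\}$$
and $Q':=\{(x,x',F)\in Q\mid(x',F)\in\mathcal U\}$. Let $Q_0$ be an irreducible component of $Q$ which contains a point with $x\notin B_0$. By Lemma \ref{lem:generic}(b) it suffices to show that $Q_0\subseteq Q'$.

The map $Q\to\mathcal U$ is a base change of $\Sigma_i\to X$, so it is open near that point by Lemma \ref{lem:generic}(c). Hence $Q_0$ maps onto $\mathcal U$. Assume that $Q_0\not\subseteq Q'$. By comparing fibre dimensions, we find a proper closed analytic subset $N\subseteq\mathcal U$ such that no fibre of $Q_0$ over $\mathcal U\setminus N$ is contained in $Q'$. The cycles $F\in T$ over which $N$ has a fibre of dimension $d$ form a proper closed analytic subset of $T$. So there is $F\in\mathcal F\cap T$ with $F\times\{F\}\not\subseteq N$, and a very general point $x\in F$ satisfies $x\notin B_0$ and $(x,F)\notin N$. As $F$ is saturated, the whole fibre of $Q$ over $(x,F)$ lies in $Q'$. This contradiction proves \eqref{eq:allmembers}.

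\medskip

\emph{Step 3.}
By \eqref{eq:allmembers}, each $F\in T^\circ$ with $F\not\subseteq B_1$ belongs to $\mathcal F$. By Proposition \ref{pro:minimal}(a), at most one member of $T^\circ$ passes through a point of $X\setminus B_1$. On the other hand, the part of $\mathcal U$ over $T^\circ$ is dense in a general fibre of the surjective map $\mathcal U\to X$. A very general fibre of this map is therefore a single point. Thus $\mathcal U\to X$ is bimeromorphic, and $\mathcal U$ is the graph of a dominant meromorphic map $X\dashrightarrow T$. Its fibre $F$ through a very general point $x$ belongs to $\mathcal F$.

The volume of the cycles in $T$ is constant, so part (a) follows from Proposition \ref{pro:minimal}(b). For (b), we may assume that $x\notin B_1$. By Lemma \ref{lem:saturated}(a), a subvariety through $x$ has the property in (b) if and only if it is saturated. By Proposition \ref{pro:minimal}(a), the fibre $F$ is the smallest such subvariety.
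\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix a K\"ahler class $\omega$, and consider the K\"ahler classes $\alpha_\ell:=\alpha+\frac1\ell\omega$ for positive integers $\ell$. Let $F$ be a fibre of the map which Theorem \ref{thm:B} associates to $\alpha_\ell$, chosen through a very general point, and let $d=\dim F$. Then $F\not\subseteq B$. As $\alpha$ is nef, we have
$$\big(d\,\eps_\gen(\alpha_\ell)\big)^d\geq\alpha_\ell^d\cdot F\geq\alpha^d\cdot F\geq(dr)^d.$$
Hence $\eps_\gen(\alpha_\ell)\geq r$. By Lemma \ref{lem:generic}(a), a very general point $x$ satisfies $\eps(\alpha_\ell,x)\geq r$ for all $\ell$ at once. On the blowup of such a point all classes $\mu^*\alpha_\ell-rE$ are nef, and so is their limit $\mu^*\alpha-rE$.
\end{proof}

\section{Examples and applications}

\begin{exa}
Let $\alpha$ be the hyperplane class on $\PP^n$, or the class of type $(1,\dots,1)$ on $(\PP^1)^n$. In both cases $\eps_\gen(\alpha)=1$, all lines are Seshadri subvarieties, and the space $T$ in Theorem \ref{thm:B} is a point. In the first case $\alpha^n=1$, so the upper bound in Theorem \ref{thm:B}(a) is attained. In the second case $\alpha^n=n!$, so the factor $1/d$ in the lower bound cannot be replaced by a number larger than $(d!)^{-1/d}<e/d$.
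\end{exa}

The second example says nothing about Theorem \ref{thm:A}, since it contains lines. For Proposition \ref{pro:sharp} we use instead Lazarsfeld's bound for hyperelliptic Jacobians \cite{Laz96}, for which we include a short argument.

\begin{proof}[Proof of Proposition \ref{pro:sharp}]
Let $(X,\Theta)$ be the Jacobian of a very general hyperelliptic curve $C$ of genus $n$, and set $\alpha:=(n!)^{-1/n}\,\Theta$.

The monodromy group of the family of hyperelliptic curves has finite index in $\mathrm{Sp}_{2n}(\Z)$ by \cite{AC79}. Hence the Hodge group of $X$ is the full symplectic group, and each Hodge class on $X$ is a rational multiple of a power of $\Theta$, see \cite[Chapter 17]{BL04}. The class $\Theta^{n-k}/(n-k)!$ is integral and indivisible. So the class of a $k$-dimensional subvariety $V$ is a positive integral multiple of it, and
$$\Theta^k\cdot V\geq\frac{n!}{(n-k)!}\geq(n!)^{k/n}.$$
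Thus $\alpha^k\cdot V\geq1$.

Let $\iota$ be the hyperelliptic involution. The map $C\to X$ given by $p\mapsto[p-\iota(p)]$ is twice the Abel--Jacobi map based at a Weierstrass point. So $\Theta$ pulls back to a class of degree $4n$ on $C$. The $2n+2$ Weierstrass points map to the origin. Lifting the map to the blowup of the origin, we get $4n\geq(2n+2)\,\eps(\Theta,0)$. By translation the same bound holds at all points. We conclude since $\sqrt[n]{n!}>n/e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:width}]
For $0<t<\eps(\alpha,x)$ the class $\mu^*\alpha-tE$ is K\"ahler, being a convex combination of a K\"ahler class and a nef class. By the symplectic blowdown of McDuff and Polterovich \cite[\S2.1]{MP94}, the open ball of radius $\sqrt{t/\pi}$ then embeds symplectically into $(X,\omega)$. So (a) follows from Theorem \ref{thm:A}.

For (b), fix $r>0$, and equip all covers of $X$ with the pullback of $\omega$. By Lelong's lower bound for the volume of analytic sets, there are $\rho_0,c_0>0$ with the following property: a subvariety of dimension $k\geq1$ of any cover of $X$ has $\omega^k$-mass at least $c_0$ in the ball of radius $\rho_0$ around each of its points. Subvarieties are connected. Hence there is a constant $D$, independent of the cover, such that each compact $k$-dimensional subvariety $V$ with $\int_V\omega^k<(kr)^k$ lies in an open ball of radius $D$.

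Let $\widetilde X$ be the universal cover of $X$. Only finitely many conjugacy classes of $\pi_1(X)$ move some point of $\widetilde X$ by a distance at most $2D$. By residual finiteness, there is a normal subgroup $\Gamma$ of finite index which avoids all nontrivial ones. Then the map $\widetilde X\to X':=\widetilde X/\Gamma$ sends each open ball of radius $D$ biholomorphically onto an open ball of radius $D$.

Therefore every subvariety $V\subseteq X'$ of dimension $k\geq1$ with $\int_V\omega^k<(kr)^k$ lifts to a compact subvariety of $\widetilde X$. As $\pi_1(X)$ is generically large, all such $V$ lie in one thin subset of $X'$. By (a), the Gromov width of $X'$ is at least $r$. Finally, an embedded ball in $X'$ lifts to $\widetilde X$, which proves the last statement.
\end{proof}

\end{document}
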